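\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\DD}{\mathbb D}
\newcommand{\LL}{\mathbb L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{1_{[0,\infty)}}
\newcommand{\vt}{\vartheta}
\newcommand{\eps}{\varepsilon}
\newcommand{\hg}{\widehat g_n}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\title{A Wilks theorem and a law of the iterated logarithm for\\
likelihood ratios under convexity constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

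\begin{abstract}
Let $\lambda_n$ be the likelihood ratio for testing the true value at a point
of a log-concave density, a convex decreasing density, or a convex regression
function. We prove that if the underlying convex function has a positive second
derivative at the point, then
\[
2\log\lambda_n\rightarrow_d\DD ,
\]
where the law of $\DD$ is continuous, is the same in all three models, and
involves no unknown parameter. For regression this was conjectured by Doss. In
the two density models we also prove that
\[
\limsup_{n\to\infty}\frac{2\log\lambda_n}{2\log\log n}=M
\quad\mbox{almost surely},
\]
where $M\in(0,1)$ is a universal constant, given by a variational problem over
Strassen's set, and $\log P(\DD>t)\sim-t/(2M)$. Corresponding results hold
whenever the function leaves its tangent like $|x-x_0|^\alpha$ with $\alpha>1$.
At a kink ($\alpha=1$) the statistic tends to infinity. The main tools are
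Lagrange duality, a deterministic stability theorem for invelopes, and limit
theorems for local empirical processes.
\end{abstract}

\section{Introduction: the likelihood ratio for the value of a convex function}

Estimation under a convexity constraint goes back to Hildreth \cite{Hil}. We
consider three standard models. Each contains an unknown convex function $g_0$,
and the parameter of interest is $y_0=g_0(x_0)$.

\begin{itemize}
\item[(L)] $X_1,X_2,\ldots$ are i.i.d.\ with a log-concave density $f$,
$g_0=-\log f$, and $x_0$ is an interior point of the support.
\item[(C)] $X_1,X_2,\ldots$ are i.i.d.\ with a convex decreasing density
$f=g_0$ on $(0,\infty)$, $x_0>0$, and $f(x_0)>0$.
\item[(R)] $Y_{ni}=g_0(x_{ni})+\eps_i$, where $g_0:[0,1]\to\RR$ is convex,
$x_0\in(0,1)$, and the $\eps_i$ are i.i.d.\ with mean $0$ and variance
$\sigma^2\in(0,\infty)$. The empirical distribution function $\FF_n$ of the
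fixed design $x_{n1}\le\cdots\le x_{nn}$ satisfies
$\|\FF_n-F\|_\infty=o(n^{-1/3})$, where $F$ has a density $f$ that is continuous
and positive at $x_0$. The Gaussian likelihood is used, whether or not the
errors are Gaussian.
\end{itemize}
In (L) and (C), $F$ and $\FF_n$ denote the true and the empirical distribution
function.

Let $\hg$ be the maximum likelihood estimator. When $g_0''(x_0)>0$, its limit
distribution was found by Groeneboom, Jongbloed and Wellner \cite{GJWa,GJWb} in
(C) and (R), and by Balabdaoui, Rufibach and Wellner \cite{BRW} in (L):
\begin{equation}\label{known}
n^{2/5}(\hg(x_0)-y_0)\rightarrow_d c\,H''(0).
\end{equation}
Here $H$ is the ``invelope'' of integrated Brownian motion plus $t^4$. The
constant $c$ involves $g_0''(x_0)$, which is harder to estimate than $y_0$
itself. It is therefore natural to base inference on
\[
\lambda_n(y)=\frac{\sup\{\mbox{likelihood of }g\}}
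{\sup\{\mbox{likelihood of }g:\ g(x_0)=y\}},
\]
with both suprema taken over the model.

For monotone functions, Banerjee and Wellner \cite{BW} discovered that
$2\log\lambda_n(y_0)$ has a limit law free of nuisance parameters. Their theorem
was extended to general response models in \cite{Ban} and to monotone densities
in \cite{GJ}. Under convexity constraints, Doss and Wellner \cite{DW} proved such
a Wilks theorem for the \emph{mode} of a log-concave density. For the
\emph{value}, Doss \cite{Doss} studied the constrained estimator in the
regression model. He conjectured that $2\log\lambda_n(y_0)$ is asymptotically
pivotal, and gave a partial proof and simulations. To our knowledge the
conjecture has remained open, as have its analogues for densities. A different
pivot, which normalizes the error by the length of a linear piece of $\hg$, was
found by Deng, Han and Sen \cite{DHS}.

A second question comes from D\"umbgen, Wellner and Wolff \cite{DWW}. They proved
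a law of the iterated logarithm (LIL) for Grenander's estimator and observed that
its constant matches the tail of Chernoff's distribution. They asked whether such
laws can shed light on the limit distributions of convex problems. We prove the
Wilks theorem and an LIL for $\lambda_n$ by a single argument, and show that the
LIL constant determines the exponential tail rate of the limit law.

Our only local assumption is that, for some $\beta\in\RR$, $\kappa>0$ and
$\alpha\ge1$,
\begin{equation}\label{local}
g_0(x)=y_0+\beta(x-x_0)+(\kappa+o(1))|x-x_0|^\alpha\qquad\mbox{as }x\to x_0 .
\end{equation}
The main case is $\alpha=2$, which holds if $g_0''(x_0)$ exists and is positive.

To describe the limit, fix $\alpha>1$. Let $\cZ$ be the space of functions
$z=z_0+\vt\one$ on $\RR$ with $\vt\in\RR$, $z_0$ continuous, and $z_0(t)=o(|t|)$
as $|t|\to\infty$. We use the norm $\|z\|=\sup_t|z(t)|/(1+|t|)$. An
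\emph{invelope} of
\[
Y_z(t)=\frac{|t|^{\alpha+2}}{(\alpha+1)(\alpha+2)}-\int_0^tz(s)\,ds
\]
is a $C^2$ function $H\ge Y_z$ such that $H''$ is convex and $H=Y_z$ on the
support of the measure $H^{(4)}$. Lemma~\ref{lem:inv} below shows that there is
exactly one, $H_z$, and that
\[
u_z(\vt)\equiv H''_{z+\vt\one}(0)
\]
is a decreasing homeomorphism of $\RR$. With $\vt_z$ denoting its inverse, put
\begin{equation}\label{defD}
\cD(z,v)=2\int_v^{u_z(0)}\vt_z(w)\,dw,\qquad
\cD(z)=\cD(z,0)=2\max_{\vt\in\RR}\int_0^\vt u_z(s)\,ds .
\end{equation}
Thus $\cD(z,\cdot)$ is strictly convex, with minimum $0$ at $v=u_z(0)$.

\section{A Wilks theorem and an LIL for the likelihood ratio}

Let $W$ be a standard two-sided Brownian motion, and let
\[
\cG=\Big\{z:\ z(t)=\int_0^t\dot z(s)\,ds,\ \ \int_\RR\dot z^2\le1\Big\}
\]
be the two-sided Strassen set. It is a compact subset of $\cZ$.

\begin{thm}\label{thm:main}
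Suppose that \eqref{local} holds with $\alpha>1$.
\begin{itemize}
\item[\rm(a)] In each of the models {\rm(L)}, {\rm(C)} and {\rm(R)},
\[
2\log\lambda_n(y_0)\rightarrow_d\DD_\alpha\equiv\cD(W).
\]
\item[\rm(b)] In {\rm(L)} and {\rm(C)}, almost surely,
\[
\limsup_{n\to\infty}\frac{2\log\lambda_n(y_0)}{2\log\log n}
=M_\alpha\equiv\max_{z\in\cG}\cD(z).
\]
\item[\rm(c)] We have $0<M_\alpha<1$ and
\[
\lim_{t\to\infty}\frac1t\log P(\DD_\alpha>t)=-\frac1{2M_\alpha}.
\]
The law of $\DD_\alpha$ has no atom in $(0,\infty)$, and the law of
$\DD\equiv\DD_2$ has no atom at all.
\end{itemize}
\end{thm}

The difficulty is that $\log\lambda_n$ is a sum over the whole sample, and the
constrained and unconstrained fits need not agree away from $x_0$. We never
estimate this sum. The derivative of $y\mapsto\log\lambda_n(y)$ is essentially a
Lagrange multiplier. The multiplier acts on the fit as an extra point mass at
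$x_0$, and the response to this mass at $x_0$ is a local quantity. Integration
then recovers the statistic. For (b) we follow the plan of \cite{DWW}, applying a
continuous functional to the local functional LIL of \cite{Mason,DM}.

The following terms describe the optimality conditions of all the fits that will
occur. A \emph{system} on an open interval $I\ni0$ is a tuple
$(U,\Psi,\Lambda,Z,G)$ such that:
\begin{itemize}
\item $\Psi$ and $U+\Psi$ are convex, $Z$ is c\`adl\`ag, and $\Lambda$ is
c\`adl\`ag and nondecreasing with $\Lambda(0)=0$;
\item $G$ is locally Lipschitz with right derivative $S+Z$, where
$dS=U\,d\Lambda$;
\item $G\ge0$, and $G=0$ on the support of the measure $(U+\Psi)''$.
\end{itemize}
A system is \emph{canonical, driven by $z\in\cZ$}, if $I=\RR$,
$\Psi(t)=|t|^\alpha$, $\Lambda(t)=t$ and $Z=z$. Canonical systems correspond to
invelopes through $G=H-Y_z$ and $U=H''-|t|^\alpha$. A sequence of systems on
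intervals $I_k$ \emph{approximates} $z\in\cZ$ if the $G_k$ have zeros tending to
$+\infty$ and zeros tending to $-\infty$, and
\begin{equation}\label{approx}
\sup_{t\in I_k}\left\{\frac{|\Psi_k(t)-|t|^\alpha|}{1+|t|^\alpha}
+\frac{|\Lambda_k(t)-t|+|Z_k(t)-z(t)|}{1+|t|}\right\}\to0 .
\end{equation}
By Lemma~\ref{lem:inv} below, $U_k(0)\to H_z''(0)$ for every such sequence.

\begin{proof}[\bf Proof of Theorem~\ref{thm:main}]
\emph{Step 1: concave criteria.}
Let $\cK$ be the cone of finite convex functions on $[X_{(1)},X_{(n)}]$ in (L),
of integrable convex decreasing functions on $(0,\infty)$ in (C), and of finite
convex functions on $[0,1]$ in (R). Then $\hg$ maximizes over $\cK$ a concave
criterion $\LL_n$, whose derivative at $g$ in the direction $h$ is
$-\int h\,dQ_g$:
\begin{align*}
\mbox{(L)}\quad&\LL_n(g)=-\int g\,d\FF_n-\int e^{-g}\,dx,
&dQ_g&=d\FF_n-e^{-g}dx;\\
\mbox{(C)}\quad&\LL_n(g)=\int\log g\,d\FF_n-\int g\,dx,
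&dQ_g&=dx-g^{-1}d\FF_n;\\
\mbox{(R)}\quad&\LL_n(g)=-\frac1{2n\sigma^2}\sum_i(Y_{ni}-g(x_{ni}))^2,
&Q_g&=\frac1{n\sigma^2}\sum_i(g(x_{ni})-Y_{ni})\delta_{x_{ni}} .
\end{align*}
In (L) and (C), normalizing a candidate to have mass one can only increase
$\LL_n$. In a neighborhood of $x_0$,
\begin{equation}\label{score}
dQ_g=dQ_{g_0}+(g-g_0)\,d\nu_g ,
\end{equation}
where, in the three models respectively,
\[
d\nu_g=\frac{e^{-g_0}-e^{-g}}{g-g_0}\,dx,\quad\frac{d\FF_n}{g\,g_0},\quad
\frac{d\FF_n}{\sigma^2};\qquad\mbox{put}\quad
J=f(x_0),\quad\frac1{f(x_0)},\quad\frac{f(x_0)}{\sigma^2}.
\]

Assume that $x_0$ lies strictly inside the range of the data, and define
\[
p_n(y)=\max\{\LL_n(g):\ g\in\cK,\ g(x_0)=y\},
\]
with $y>0$ in (C). The maximum is attained, say at $g_{n,y}$. In (L) and (R)
this follows by linear interpolation between the data points and $x_0$, which
leaves a coercive problem, respectively a least squares problem on a polyhedron,
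in finitely many variables (cf.\ \cite{DR}). In (C) the bound
$g(x)\le x^{-1}\int g$ keeps $\int g$ bounded along a maximizing sequence, and
Helly's theorem and Fatou's lemma apply. The function $p_n$ is finite and
concave, and is maximal at $\widehat y_n=\hg(x_0)$.

\step{Step 2: a deterministic claim.}
Take $m=n$ for (a) and $m=n/(2\log\log n)$ for (b). Put
\[
b_n=(mJ\kappa^2)^{-1/(2\alpha+1)},\qquad a_n=\kappa b_n^\alpha,\qquad
\mbox{so that}\quad mJb_na_n^2=1 .
\]
Fix a small $\delta_0>0$ and let
\[
Z_n(t)=\frac{Q_{g_0}(x_0,x_0+b_nt]}{Jb_na_n}\quad\mbox{for }|t|\le\delta_0/b_n,
\qquad Z_n(t)=0\quad\mbox{otherwise}.
\]
Intervals are oriented, so that $Q(x_0,x]=-Q(x,x_0]$ for $x<x_0$. Call a sequence
of samples, indexed by a subsequence of the integers, \emph{regular with limit
$z\in\cZ$} if $\|\FF_n-F\|_\infty=o(n^{-1/3})$, $\hg\to g_0$ uniformly on a fixed
neighborhood of $x_0$, and $\|Z_n-z\|\to0$. In Steps 3--6 we show that for every
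regular sequence,
\begin{equation}\label{claim}
\frac mn\,2\log\lambda_n(y_0+a_nv_n)\to\cD(z,v)\qquad\mbox{whenever }v_n\to v\in\RR .
\end{equation}

\step{Step 3: the constrained fits are consistent.}
Let $y_n\to y_0$ and $g_n=g_{n,y_n}$. The competitor $\hg+y_n-\widehat y_n$, or
$(y_n/\widehat y_n)\hg$ in (C), shows that $\LL_n(\hg)-\LL_n(g_n)\to0$.
Optimality of $\hg$ gives $\int(g_n-\hg)\,dQ_{\hg}\ge0$. Hence, with
$d=g_n-\hg$, the difference $\LL_n(\hg)-\LL_n(g_n)$ is at least
\[
\int e^{-\hg}(e^{-d}-1+d)\,dx,\qquad
\int\Big(\frac{g_n}{\hg}-1-\log\frac{g_n}{\hg}\Big)d\FF_n,\qquad
\frac1{2\sigma^2}\int d^2\,d\FF_n ,
\]
respectively. So every fixed subinterval of a neighborhood of $x_0$ contains
points $x_n$ with $(g_n-g_0)(x_n)\to0$. Since $g_n$ is convex and $g_0$ is
continuous, $g_n\to g_0$ uniformly on a smaller fixed neighborhood.

\step{Step 4: the constrained fits are systems.}
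Put
\[
\pi_n(v)=m\{p_n(y_0+a_nv)-p_n(\widehat y_n)\}.
\]
Let $y_n=y_0+a_nv_n\to y_0$, where for now $v_n$ need not be bounded, and let
$\vt_n$ be a supergradient of $\pi_n$ at $v_n$. Then
$\theta_n=Jb_na_n\vt_n$ is a supergradient of $p_n$ at $y_n$, so that
\begin{equation}\label{lagrange}
g_n=g_{n,y_n}\quad\mbox{maximizes}\quad\LL_n(g)-\theta_ng(x_0)
\quad\mbox{over all of }\cK .
\end{equation}
For $s$ near $x_0$, adding small multiples of $(s-\cdot)_+$ to $g_n$ shows that
\[
\widetilde G(s)\equiv\int(s-x)_+\,(Q_{g_n}+\theta_n\delta_{x_0})(dx)\ge0 .
\]
For a compact interval $A$ around $x_0$ we may also subtract small multiples of
$\int_A(s-\cdot)_+\,g_n''(ds)$. This gives
$\int_A\widetilde G(s)\,g_n''(ds)\le0$. Hence $\widetilde G$ vanishes on the
support of $g_n''$ near $x_0$.

By Step 3 we can choose $\delta_n\to0$ so slowly that
$T_n\equiv\delta_n/b_n\to\infty$ and $\sup|g_n-g_0|=o(\delta_n^\alpha)$ on a
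fixed neighborhood of $x_0$. On $I_n=(-T_n,T_n)$ define
\begin{align*}
U_n(t)&=\frac{(g_n-g_0)(x_0+b_nt)}{a_n},&
\Psi_n(t)&=\frac{g_0(x_0+b_nt)-y_0-\beta b_nt}{a_n},\\
\Lambda_n(t)&=\frac{\nu_{g_n}(x_0,x_0+b_nt]}{Jb_n},&
G_n(t)&=\frac{\widetilde G(x_0+b_nt)}{Jb_n^2a_n}.
\end{align*}
By \eqref{score}, $(U_n,\Psi_n,\Lambda_n,Z_n+\vt_n\one,G_n)$ is a system, and
$U_n(0)=v_n$. Uniformly on $I_n$ we have $\Psi_n(t)=(1+o(1))|t|^\alpha$ by
\eqref{local}. We also have $\Lambda_n(t)=(1+o(1))t+o(1)$, because $f$ is
continuous at $x_0$ and $\|\FF_n-F\|_\infty=o(b_n)$. Moreover
\begin{equation}\label{macro}
T_n^{-\alpha}(U_n+\Psi_n)(T_nt)\to|t|^\alpha\qquad\mbox{locally uniformly}.
\end{equation}
As $\alpha>1$, the function $U_n+\Psi_n$ is eventually not affine on
$(T_n/2,T_n)$ or on $(-T_n,-T_n/2)$. So $G_n$ has zeros in both intervals. If
$\vt_n\to\vt$, the systems therefore approximate $z+\vt\one$, and
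Lemma~\ref{lem:inv} gives
\begin{equation}\label{key}
\vt_n\to\vt\in\RR\quad\Longrightarrow\quad v_n\to u_z(\vt).
\end{equation}

\step{Step 5: integrating the multiplier.}
Zero is a supergradient of $\pi_n$ at $\widehat v_n=(\widehat y_n-y_0)/a_n$, so
$\widehat v_n\to u_z(0)$ by \eqref{key}. Now let $v_n\to v$, and let $\vt_n$ be
any supergradient at $v_n$. Suppose that $\vt_n\to+\infty$ along a subsequence.
Each fixed $\vt>0$ is then eventually a supergradient at some
$w_n\in[v_n,\widehat v_n]$, and \eqref{key} gives $v\le u_z(\vt)$. This
contradicts $u_z(+\infty)=-\infty$. The case $\vt_n\to-\infty$ is symmetric. Thus
$\vt_n$ is bounded, and \eqref{key} shows that $\vt_n\to\vt_z(v)$. By bounded
convergence,
\begin{equation}\label{profile}
-2\pi_n(v_n)=2\int_{v_n}^{\widehat v_n}\pi_n'(w)\,dw\to\cD(z,v).
\end{equation}
In model (R) this is \eqref{claim}.

\step{Step 6: normalization.}
In (L) and (C) we have $\log\lambda_n(y)=n\{p_n(\widehat y_n)-p_n^*(y)\}$, where
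$p_n^*(y)$ is the supremum of $\LL_n$ over the \emph{probability} densities of
the model with $g(x_0)=y$. Clearly $p_n^*\le p_n$. Also
\begin{equation}\label{quasi}
p_n^*(y)\ge\min\{p_n^*(y_1),p_n^*(y_2)\}\qquad\mbox{for }y_1\le y\le y_2 .
\end{equation}
To see this, join two candidates $g$ by their normalized convex combinations. (In
(L), first shrink their supports continuously to $[X_{(1)},X_{(n)}]$ and
renormalize.) Along this path $g(x_0)$ moves continuously, and $\LL_n$ stays at
or above the smaller of its two end values.

Fix $w\in\RR$ and $y=y_0+a_nw$. Perturb \eqref{lagrange} by constants in (L) and
by multiples of $g_n$ in (C). This shows that the mass of the fit $g_{n,y}$ is
$1+\theta_n$, respectively $1-\theta_ny$. By Step 5,
$\theta_n=O(b_na_n)=o(a_n)$. Normalizing the fit therefore gives
$p_n^*(y')\ge p_n(y)$ for some $y'=y+o(a_n)$. Taking $w=v\pm\eps$ and using
\eqref{quasi}, we find that for large $n$,
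\[
\min_\pm p_n(y_0+a_n(v\pm\eps))\le p_n^*(y_0+a_nv_n)\le p_n(y_0+a_nv_n).
\]
Now \eqref{claim} follows from \eqref{profile} on letting $\eps\downarrow0$.

\step{Step 7: proof of {\rm(a)}.}
We first check the consistency of $\hg$. Almost sure uniform convergence on
compact subsets of the interior of the support is given by
\cite[Theorem 2.15]{DSS} in (L) and by \cite[Theorem 3.2]{GJWb} in (C).

In (R), let $\langle\cdot,\cdot\rangle_n$ and $\|\cdot\|_n$ be the empirical
inner product and norm. Let $g$ be convex with $\|g\|_n\le1$. Its truncation at
$\pm K$ has variation at most $4K$, and differs from $g$ at no more than $n/K^2$
design points. Summation by parts and the Cauchy--Schwarz inequality give
\[
|\langle\eps,g\rangle_n|\le\frac{5K}n\max_{j\le n}\Big|\sum_{i\le j}\eps_i\Big|
+\Big(\frac1K+\frac1n\sum_{i\le n}\eps_i^21\{\eps_i^2>K\}\Big)^{1/2}.
\]
So the supremum $\eta_n$ of the left side over such $g$ is $o_p(1)$. Since
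$\|\hg-g_0\|_n^2\le2\eta_n(\|\hg\|_n+\|g_0\|_n)$, we get
$\|\hg-g_0\|_n\to_p0$. Uniform convergence near $x_0$ follows as in Step 3.

With $m=n$, the definition of $J$ makes ${\rm Var}\,Z_n(t)\to|t|$ in all three
models. By the invariance principle for local empirical processes, or for partial
sums, $Z_n\Rightarrow W$ uniformly on compact sets. The martingale maximal
inequality gives $E\sup_{|t|\le K}Z_n(t)^2\le CK$ for $K\ge1$; in (C) use also
\eqref{parts} below. Summing over dyadic ranges,
\[
P\Big(\sup_{|t|\ge K}|Z_n(t)|/|t|>\eps\Big)\le\frac C{\eps^2K}.
\]
Hence $Z_n\Rightarrow W$ in the norm $\|\cdot\|$. By the almost sure
representation theorem \cite[Theorem 1.10.4 and Addendum 1.10.5]{VW}, there are
copies of the samples that are almost surely regular, with a Brownian path as
limit. Part (a) follows from \eqref{claim}.

\step{Step 8: proof of {\rm(b)}.}
Let
\[
A_n(t)=\Big(\frac m{f(x_0)b_n}\Big)^{1/2}(\FF_n-F)(x_0,x_0+b_nt],
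\qquad|t|\le\delta_0/b_n .
\]
In (L), $Z_n=A_n$. In (C), $dZ_n(t)=-\{f(x_0)/f(x_0+b_nt)\}\,dA_n(t)$. Since
$1/f$ is Lipschitz near $x_0$, integration by parts gives
\begin{equation}\label{parts}
|Z_n(t)+A_n(t)|\le Cb_n|t|\sup_{|s|\le|t|}|A_n(s)| .
\end{equation}
Take $m=n/(2\log\log n)$. The local functional LIL (\cite{Mason},
\cite[Theorem 1.1]{DM}) states the following. If $f$ is continuous and positive
at $x_0$, and eventually $b_n\downarrow0$, $nb_n\uparrow\infty$ and
$nb_n/\log\log n\to\infty$, then almost surely $(A_n)$ is relatively compact for
locally uniform convergence, with limit set $\cG$.

To pass to the norm $\|\cdot\|$ we need a growth bound. Let $B$ be an interval
with endpoint $x_0$ and length at most $\delta_0$. The exponential inequality for
the local empirical process \cite[Section 11.1]{SW} and Ottaviani's inequality
give, for $0<r\le NF(B)$,
\[
P\Big(\max_{n\le N}\sup_{x\in B}n|(\FF_n-F)(x_0,x]|>r\Big)
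\le C\exp\Big(-\frac{r^2}{CNF(B)}\Big).
\]
Apply this with $N=2^j$, with $B$ of length $\min(\delta_0,2^{i+1}b_N)$, and with
$r=K2^{3i/4}(Nb_N\log j)^{1/2}$, for all $i\ge0$ such that
$2^ib_N\le2\delta_0$. For large $j$ the condition on $r$ holds, and the bound is
$C\exp(-K^22^{i/2}\log j/C)$. For large $K$ this is summable over $i$ and $j$.
Since $1\le b_n/b_N\le2$ for $N/2<n\le N$, almost surely
$|A_n(t)|\le C(1+|t|)^{3/4}$ for all $|t|\le\delta_0/b_n$ and all large $n$.

By \eqref{parts} and the symmetry of $\cG$, the sequence $(Z_n)$ is therefore
almost surely relatively compact in $\|\cdot\|$, with limit set $\cG$. The other
two conditions for regularity hold almost surely. By \eqref{claim}, the set of
limit points of $2\log\lambda_n(y_0)/(2\log\log n)$ is $\cD(\cG)$. As $\cD$ is
continuous by Lemma~\ref{lem:inv}, this proves (b).

\medskip
Part (c) is proved in Lemmas~\ref{lem:M} and~\ref{lem:atoms} of
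Section~\ref{sec:var}.
\end{proof}

The two lemmas that follow are deterministic. Bounding the gaps between knots
first is the approach of Mammen \cite{Mam} and \cite{GJWb}.

\begin{lemma}\label{lem:bounds}
Let $(U_k,\Psi_k,\Lambda_k,Z_k,G_k)$ approximate $z\in\cZ$.
\begin{itemize}
\item[\rm(i)] For every $\eta>0$ there is an $R_0$ with the following property.
For each $R\ge R_0$ and all large $k$, every subinterval of $[-4R,4R]$ of length
$\eta R$ contains a zero of $G_k$, and $|U_k|\le CR^\alpha$ on $[-3R,3R]$. Here
$C$ depends only on $\|z\|$ and $\alpha$.
\item[\rm(ii)] Every subsequence of $(U_k)$ has a further subsequence converging
locally uniformly to the first component of a canonical system driven by $z$.
\end{itemize}
\end{lemma}

\begin{proof}[\bf Proof]
We often omit the index $k$. At a zero $\tau$ of $G$ we have
$G'(\tau-)\le0\le G'(\tau+)$. So some convex combination $S^*(\tau)$ of
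$S(\tau-)$ and $S(\tau)$ satisfies
\[
|S^*(\tau)|\le\max\{|Z(\tau-)|,|Z(\tau)|\}\le C(1+|\tau|).
\]
For zeros $\tau_1<\tau_2$, let $\Lambda^*$ be the restriction of $d\Lambda$ to
$[\tau_1,\tau_2]$, with the atoms at the endpoints split according to these
convex combinations. For a polynomial $q$, two integrations by parts give
\begin{equation}\label{ibp}
\int qU\,d\Lambda^*=\big[qS^*\big]_{\tau_1}^{\tau_2}
+\int_{\tau_1}^{\tau_2}q'Z\,dt+\int_{\tau_1}^{\tau_2}q''G\,dt .
\end{equation}

Suppose that the assertion about zeros fails. Then along a subsequence there are
consecutive zeros with $h=\tau_2-\tau_1\to\infty$ and $\tau_1/h\to s_0\in\RR$.
On $[\tau_1,\tau_2]$, \eqref{approx} gives $\Psi(t)=|t|^\alpha+o(h^\alpha)$,
$\Lambda(t)=t+o(h)$ and $Z=O(h)$. Let $q$ be $t^2$ minus its projection in
$L^2(\Lambda^*)$ onto the affine functions. Then $h^{-2}q(hs)\to q_0(s)$, where
\[
q_0=\rho'',\qquad\rho(s)=(s-s_0)^2(s_0+1-s)^2/12 .
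\]
Since $U+\Psi$ is affine between consecutive zeros,
\[
h^{-3-\alpha}\int qU\,d\Lambda^*=-h^{-3-\alpha}\int q\Psi\,d\Lambda^*
\to-\int_{s_0}^{s_0+1}\rho(s)\,\alpha(\alpha-1)|s|^{\alpha-2}\,ds<0 .
\]
But $q''=2$ and $G\ge0$, so \eqref{ibp} gives $\int qU\,d\Lambda^*\ge-O(h^3)$.
This is a contradiction.

We may assume $\eta\le1/10$. Every subinterval of $[-4R,4R]$ of length $R/2$ then
contains zeros with $\tau_2-\tau_1\ge R/4$. For large $k$ the mass of $\Lambda^*$
is at least $R/8$, while $|\int U\,d\Lambda^*|\le CR$ by \eqref{ibp} with $q=1$.
As $U$ is continuous, the subinterval contains a point where $|U|\le C$, and
hence $|U+\Psi|\le CR^\alpha$. By convexity, such points near $\pm4R$ bound
$U+\Psi$ from above on $[-3R,3R]$. For a lower bound at $t\in[-3R,3R]$,
extrapolate the chord through two such points on one side of $t$, at distances in
$[R/2,R]$ and $[3R/2,2R]$ from it. This proves (i).

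For (ii), the convex functions $U_k+\Psi_k$ are locally bounded, so a subsequence
converges locally uniformly to a convex function $U+|t|^\alpha$. The $G_k$ have
zeros in a fixed bounded interval, and $S_k^*$ is bounded there. Along a further
subsequence, therefore, $S_k\to S$ and $G_k\to G\ge0$ locally uniformly, with
$S'=U$ and $G'=S+z$. The measures $\mu_k=(U_k+\Psi_k)''$ converge vaguely to
$\mu=(U+|t|^\alpha)''$. So $G_k\,d\mu_k=0$ implies $G\,d\mu=0$.
\end{proof}

For $c>0$ put $z^{(c)}(t)=c^{\alpha+1}z(t/c)$. The next proof combines the sign
condition behind the uniqueness theorem of \cite{GJWa} with a cutoff argument of
Caccioppoli type.

\begin{lemma}\label{lem:inv}
Each $z\in\cZ$ drives exactly one canonical system; denote its first component by
$U[z]$. For every sequence of systems approximating $z$, we have $U_k\to U[z]$
locally uniformly. The function $u_z(\vt)=U[z+\vt\one](0)$ is a decreasing
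homeomorphism of $\RR$. The functional $\cD$ is continuous on $\cZ$, and
\begin{equation}\label{scaling}
\cD(z^{(c)})=c^{2\alpha+1}\cD(z).
\end{equation}
\end{lemma}

\begin{proof}[\bf Proof]
\emph{Existence.} Let $t_i=i/k$. Let $\Lambda_k$ and $Z_k$ be the step functions
with jumps $1/k$ and $z(t_i)-z(t_{i-1})$ at $t_i$, $|i|\le k^2$, normalized by
$\Lambda_k(0)=0$ and $Z_k(0)=z(0)$. Let $U_k$ minimize
\begin{equation}\label{grid}
E_k(U;z)=\frac12\int U^2\,d\Lambda_k+\int U\,dZ_k
\quad\mbox{over all $U$ with $U+|t|^\alpha$ convex}.
\end{equation}
This is a finite least squares problem. As in Step 4,
$G_k(t)=\int(t-s)_+(U_k\,d\Lambda_k+dZ_k)(s)$ is nonnegative and vanishes on the
support of $(U_k+|t|^\alpha)''$. Affine perturbations show that it also vanishes
for $|t|\ge k$. These systems on $(-k-1,k+1)$ approximate $z$, and
Lemma~\ref{lem:bounds}(ii) yields a canonical system.

\medskip\noindent\emph{Uniqueness and monotonicity.}
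In a canonical system the zeros of $G$ are unbounded in both directions.
Otherwise $U$ would equal an affine function minus $|t|^\alpha$ on a half-line,
and $G$ would tend to $-\infty$ there. So Lemma~\ref{lem:bounds}(i) applies to a
canonical system, viewed as a constant sequence.

Consider canonical systems driven by $z_1$ and $z_2$, where $z_1-z_2=\vt\one$.
Put $V=U_1-U_2$ and $\Delta=G_1-G_2$. We claim that
\begin{equation}\label{rigid}
\vt V(0)\ge0\quad\Longrightarrow\quad V\equiv0,\ \ \Delta\equiv0,\ \ \vt=0 .
\end{equation}
We have $d\Delta'=V\,dt+\vt\delta_0$ and $dV'=\mu_1-\mu_2$, where
$\mu_i=(U_i+|t|^\alpha)''$. Since $\Delta\le0$ on the support of $\mu_1$ and
$\Delta\ge0$ on the support of $\mu_2$, the measure $\Delta\,dV'$ is nonpositive.
Let $\chi\ge0$ be smooth, equal to $1$ on $[-R,R]$ and to $0$ outside $[-2R,2R]$,
with $|\chi'|\le C/R$ and $|\chi''|\le C/R^2$. Integration by parts gives
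\begin{equation}\label{energy}
0\ge\int\chi\Delta\,dV'
=\int\chi V^2\,dt+\vt V(0)+\int(2\chi'\Delta'+\chi''\Delta)V\,dt .
\end{equation}

Fix a small $\eta$, let $R$ be large, and put $\Gamma=\eta R$. Each subinterval
of $[-3R,3R]$ of length $\Gamma$ contains zeros of both $G_1$ and $G_2$, and
hence a zero of $\Delta$. For $R\le|t|\le2R$, Rolle's theorem then gives a zero
of $\Delta'$ in $[t-2\Gamma,t+2\Gamma]$. Consequently
\[
|\Delta'(t)|\le\int_{t-2\Gamma}^{t+2\Gamma}|V|,\qquad
|\Delta(t)|\le2\Gamma\int_{t-2\Gamma}^{t+2\Gamma}|V| .
\]
Write $\cE(R)=\int_{-R}^RV^2$. If $\vt V(0)\ge0$, then \eqref{energy} and the
Cauchy--Schwarz inequality give $\cE(R)\le C\eta\,\cE(3R)$ for all large $R$,
with an absolute constant $C$. By Lemma~\ref{lem:bounds}(i),
$\cE(R)=O(R^{2\alpha+1})$. Choosing $C\eta<3^{-2\alpha-1}$ and iterating, we get
$V\equiv0$. Then $\Delta$ is affine on each half-line and has infinitely many
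zeros on each. So $\Delta\equiv0$ and $\vt=0$, which proves \eqref{rigid}.

With $\vt=0$, \eqref{rigid} gives uniqueness, and the convergence $U_k\to U[z]$
follows from Lemma~\ref{lem:bounds}(ii). With $\vt\ne0$, it shows that $u_z$ is
strictly decreasing.

\medskip\noindent\emph{Continuity and scaling.}
If $\|z_k-z\|\to0$, the canonical systems driven by $z_k$ approximate $z$. Hence
$u_z(\vt)$ is jointly continuous in $(z,\vt)$. By uniqueness,
$U[z^{(c)}](t)=c^\alpha U[z](t/c)$, so that
\[
u_{z^{(c)}}(c^{\alpha+1}\vt)=c^\alpha u_z(\vt).
\]
This gives \eqref{scaling}. Now take $c=|\vt|^{-1/(\alpha+1)}$ and let
$\vt\to\pm\infty$. Then $\|z^{(c)}\|\le c^\alpha\|z\|\to0$, so
$c^\alpha u_z(\vt)\to u_0(\pm1)$. Since $u_0(1)<u_0(0)=0<u_0(-1)$, it follows
that $u_z(\pm\infty)=\mp\infty$. Thus $u_z$ is a homeomorphism. Its inverse is
also jointly continuous, and so $\cD$ is continuous.
\end{proof}

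\section{Comparisons, and what happens at a kink}

The constant $J$ plays two roles in the proof. It is the local curvature of the
criterion, and it is the local variance of the score. This information identity
removes $J$ from the limit, as in the parametric theorem of Wilks, and the choice
of $b_n$ removes $\kappa$. By contrast, the constants in \eqref{known} and in the
LIL of \cite{DWW} depend on the unknown function.

In a regular model with one parameter, the analogue of $\cD$ is the square of a
linear functional. The limit law is then $\chi^2_1$ and the LIL constant is $1$.
By Theorem~\ref{thm:main}(c), our constant is strictly smaller and our tail is
strictly lighter.

One might hope that $2\log\lambda_n(y_0)$ is at least bounded in probability for
every convex $g_0$. This is false, and the restriction $\alpha>1$ is sharp. Note
that \eqref{local} holds with $\alpha=1$ exactly when $g_0$ is not differentiable
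at $x_0$.

\begin{thm}\label{thm:kink}
If $g_0'(x_0-)<g_0'(x_0+)$, then $2\log\lambda_n(y_0)\to\infty$ in probability in
each of the models {\rm(L)}, {\rm(C)} and {\rm(R)}.
\end{thm}

\begin{proof}[\bf Proof]
Take $\alpha=1$ and $m=n$. The definitions in Steps 1 and 2, Step 3, Step 4 up to
\eqref{macro}, and the construction of regular samples in Step 7 did not use
$\alpha>1$. So we may assume that the samples are regular, with a Brownian path
$W$ as limit. Let $g_n=g_{n,y_0}$ and form its system as in Step 4. We need no
bound on $\vt_n$. The function $C_n=U_n+\Psi_n$ is convex with $C_n(0)=0$. Primes
denote right derivatives. By \eqref{macro}, $|C_n'|\le1+o(1)$ on $I_n$, and
$C_n'(sT_n)\to1$ for each $s\in(0,1)$. Also $\Psi_n'\ge1$ on $[0,T_n)$.

We first show that $C_n'(t_0)\to1$ for each $t_0>0$. If not, then
$C_n'(t_0)\le1-c$ along a subsequence, for some $c>0$. Let
$\tau=\inf\{t:C_n'(t)>1-c\}$ and fix $K\ge4$. For large $n$ we have
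$t_0\le\tau<T_n/K$. The point $\tau$ lies in the support of $C_n''$, so
$G_n(\tau)=0$ and $G_n'(\tau-)\le0$. Moreover $U_n(\tau)\le-c\tau$ and
$U_n'\le o(1)$ on $[0,T_n)$, so $U_n\le-c\tau/2$ on $[\tau,K\tau]$. Hence, for
large $n$,
\begin{align*}
0\le G_n(K\tau)
&\le\int_\tau^{K\tau}\Big\{Z_n(t)-Z_n(\tau-)+\int_{[\tau,t]}U_n\,d\Lambda_n\Big\}dt\\
&\le2K\tau\sup_{[0,K\tau]}|Z_n|-\frac{c\tau}8(K\tau)^2 .
\end{align*}
Thus $\sup_{[0,T]}|Z_n|\ge ct_0T/16$ for some $T\ge Kt_0$. For large $K$ this
contradicts $\|Z_n-W\|\to0$ and $W(t)=o(|t|)$. The same argument applies to the
left of $0$. So $C_n(t)\to|t|$ and $U_n\to0$, locally uniformly.

Next we improve on $g_n$ by giving up the constraint. Let $v\ge0$ have compact
support in $(-T,T)$, with $|t|+v(t)$ convex, and let $\eps>0$. On $[-T,T]$
replace $C_n$ by
\[
C_n+v_n\equiv\max\{C_n,\ |t|+v-\eps\}.
\]
For large $n$ this changes nothing near $\pm T$, so it defines a new element
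$\widetilde g_n$ of $\cK$. We have $v_n\to v_\eps\equiv(v-\eps)_+$ uniformly. By
convexity, the derivatives converge boundedly almost everywhere. Let
$\Lambda_{n,s}$ be defined like $\Lambda_n$, with $g_n+s(\widetilde g_n-g_n)$ in
place of $g_n$. By $p_n^*\le p_n$ and \eqref{score},
\begin{align*}
2\log\lambda_n(y_0)&\ge2n\{\LL_n(\widetilde g_n)-\LL_n(g_n)\}\\
&=-2\int v_n\,dZ_n-2\int_0^1\!\!\int v_n(U_n+sv_n)\,d\Lambda_{n,s}\,ds
\ \to\ -2\int v_\eps\,dW-\int v_\eps^2 .
\end{align*}
Here $\int v\,dW=-\int v'W\,dt$ is defined pathwise. Letting $\eps\downarrow0$,
we obtain, for all such $v$ simultaneously,
\begin{equation}\label{gain}
\liminf_n2\log\lambda_n(y_0)\ge-2\int v\,dW-\int v^2 .
\end{equation}

Finally let $e_j(t)=2^{-3j/2}(2^j-|t|)_+$ and $\xi_j=-\int e_j\,dW$ for $j\ge1$.
We have $0\le\int e_ie_j\le2^{-|i-j|/2}$, and $(\xi_j)$ is a nondegenerate
stationary ergodic Gaussian sequence. For $0<\gamma\le1$ the function
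$v=\gamma\sum_{j\le N}1\{\xi_j>0\}e_j$ is admissible, because
$\sum_j2^{-3j/2}<1$. For this $v$ the right side of \eqref{gain} is at least
\[
2\gamma\sum_{j\le N}(\xi_j)_+-6\gamma^2N .
\]
If $3\gamma<E(\xi_1)_+$, this tends to infinity almost surely as $N\to\infty$.
\end{proof}

\section{The variational problem and the limit law}\label{sec:var}

Again let $\alpha>1$. Step 5 applies without change to the finite problem
\eqref{grid}, because adding $\vt U(0)$ to $E_k$ amounts to replacing $z$ by
$z+\vt\one$. It gives
\begin{equation}\label{gridD}
\cD(z)=\lim_{k\to\infty}2\Big\{\min_{U(0)=0}E_k(U;z)-\min E_k(U;z)\Big\}.
\end{equation}
It also shows that the constrained minimizers converge locally uniformly to
\[
U^0[z]\equiv U[z+\vt_z(0)\one].
\]
With $z=W$, \eqref{gridD} provides a way to simulate $\DD_\alpha$.

\begin{lemma}\label{lem:M}
We have $0<M_\alpha<1$, and $t^{-1}\log P(\DD_\alpha>t)\to-1/(2M_\alpha)$ as
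$t\to\infty$.
\end{lemma}

\begin{proof}[\bf Proof]
The map $z\mapsto z^{(c)}$ multiplies both $\cD(z)$ and $\int\dot z^2$ by
$c^{2\alpha+1}$. Hence
\begin{equation}\label{ratio}
M_\alpha=\max\Big\{\cD(z)\Big/\!\int\dot z^2:\ z(0)=0,\ \ 0<\int\dot z^2<\infty\Big\}.
\end{equation}
Let $v=(1-|t|^\alpha)_+$ and $z=-\int_0^tv$. Then $U=v$ and $G=0$ form the
canonical system driven by $z$. So $u_z(0)=1$ and $\cD(z)>0$. This shows that
$M_\alpha>0$.

Let $z\in\cG$ attain $M_\alpha$. Then $\dot z\ne0$, so there is a smooth $v$ with
compact support in $\RR\setminus\{0\}$ and $\int v\dot z<0$. After multiplying $v$
by a small positive constant, $v+|t|^\alpha$ is convex and
$\int v^2+2\int v\dot z<0$. This $v$ is admissible in the constrained minimum in
\eqref{gridD}, and $2E_k(v;z)\to\int v^2+2\int v\dot z$. Dropping the convexity
constraint in the other minimum gives
\[
2\min E_k(U;z)\ge-k\sum_i(z(t_i)-z(t_{i-1}))^2\ge-\int\dot z^2\ge-1 .
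\]
Therefore $M_\alpha\le1+\int v^2+2\int v\dot z<1$.

By Brownian scaling, $W^{(c)}$ has the law of $c^{\alpha+1/2}W$. So
\eqref{scaling} gives
\[
P(\DD_\alpha>t)=P(\cD(t^{-1/2}W)>1).
\]
Schilder's theorem in the norm $\|\cdot\|$ \cite[Section 1.3]{DS} says that
$t^{-1/2}W$ satisfies a large deviation principle with speed $t$ and rate
function $\frac12\int\dot z^2$. By \eqref{ratio} and scaling, the infimum of this
function equals $1/(2M_\alpha)$ both on the open set $\{\cD>1\}$ and on the
closed set $\{\cD\ge1\}$.
\end{proof}

The next proof uses the standard method of restricting a Wiener functional to
Cameron--Martin lines; see \cite{BH}.

\begin{lemma}\label{lem:atoms}
We have $P(\DD_\alpha=d)=0$ for every $d>0$, and $P(\DD_2=0)=0$.
\end{lemma}

\begin{proof}[\bf Proof]
Let $h$ be smooth with compact support, and put $z_s=z+s\int_0^th$. The
minimizers in \eqref{gridD} are unique on the grid. So each minimum is
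differentiable in $s$, with derivative $\sum_iU(t_i)\int_{t_{i-1}}^{t_i}h$, where
$U$ is the corresponding minimizer. Lemma~\ref{lem:inv} and Step 5 also apply
when $s=s_k$ converges. Hence these derivatives converge uniformly for bounded
$s$, and
\[
\frac d{ds}\cD(z_s)=2\int h\,(U^0[z_s]-U[z_s])\,dt .
\]
Let $B_h$ be the set of $z$ for which $\cD(z)=d$ and
$\int h(U^0[z]-U[z])\ne0$. For every $z$, the set $\{s:z_s\in B_h\}$ consists of
isolated points, so it has Lebesgue measure zero. The theorems of Fubini and
Cameron--Martin give $P(W\in B_h)=0$. If $\cD(z)=d>0$, then
$U[z](0)\ne0=U^0[z](0)$. So $z\in B_h$ for some $h$ in a fixed countable family
of bump functions. This proves the first assertion.

Now let $\alpha=2$ and $U=U[W]$. We must show that $P(U(0)=0)=0$. A shift changes
$t^2$ only by an affine function, so $U$ is stationary by uniqueness. It
therefore suffices to show that the zero set of $U$ is almost surely Lebesgue
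null. On each component of $\{G>0\}$ we have $U''=-2$, so $U$ has only countably
many zeros in $\{G>0\}$. On $\{G=0\}$ we have $G'=0$, that is, $W=-S$ with
$S\in C^1$. Thus $W$ has a finite approximate derivative at every density point
of $\{G=0\}$. At any fixed point this has probability zero, by Brownian scaling.
By Fubini's theorem, $\{G=0\}$ is almost surely null.
\end{proof}

\begin{example}
For the normal, logistic and Gumbel densities, and for gamma densities with shape
parameter larger than $1$, model (L) has $\alpha=2$ at every interior point. The
limit law is $\DD$ and the LIL constant is $M=M_2$.
\end{example}

\begin{example}
For $f(x)=e^{-x}$ or $f(x)=(1+x)^{-2}$ in model (C), the same $\DD$ and $M$ appear
at every $x_0>0$.
\end{example}

\begin{example}
Let $f(x)$ be proportional to $\exp(-|x|^\alpha)$ in model (L), and let $x_0=0$.
For $\alpha>1$ the limit is $\DD_\alpha$. For the Laplace density, $\alpha=1$, the
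test with any fixed critical value rejects the true value with probability
tending to one.
\end{example}

\section{Corollaries on confidence intervals}

For $d>0$ let
\[
\mathcal C_n(d)=\{y:\ 2\log\lambda_n(y)\le d\}.
\]
This set is an interval, by \eqref{quasi} or by the concavity of $p_n$. In (L) the
map $y\mapsto e^{-y}$ turns it into an interval for $f(x_0)$. Along a regular
sequence with limit $z$, \eqref{claim} shows that the endpoints of
$a_n^{-1}(\mathcal C_n(dn/m)-y_0)$ converge to the two solutions $v$ of
$\cD(z,v)=d$. With Step 7 and Theorem~\ref{thm:main}(c), this gives intervals that
require no bandwidth and no estimate of the curvature.

\begin{cor}\label{cor:ci}
Suppose that \eqref{local} holds with $\alpha=2$. For $\gamma\in(0,1)$ choose
$d_\gamma$ with $P(\DD>d_\gamma)=\gamma$. In each of the three models,
\[
P(y_0\in\mathcal C_n(d_\gamma))\to1-\gamma .
\]
The length of $\mathcal C_n(d_\gamma)$, multiplied by $(nJ)^{2/5}\kappa^{-1/5}$,
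converges in distribution to the length of $\{v:\cD(W,v)\le d_\gamma\}$. For all
sufficiently small $\gamma$, $d_\gamma$ is smaller than the corresponding
$\chi^2_1$ quantile.
\end{cor}

In (R), an unknown $\sigma^2$ may be replaced by the mean squared residual of
$\hg$, which is consistent by Step 7. The design condition holds for equally
spaced points. It also holds almost surely for an i.i.d.\ design with density $f$
that is independent of the errors.

Using Step 8 in place of Step 7, we obtain intervals that hold for all large $n$
at once. Since $M_\alpha<1$, one threshold serves for every $\alpha>1$.

\begin{cor}
In {\rm(L)} or {\rm(C)}, suppose that \eqref{local} holds with some $\alpha>1$,
and let $c>0$. Almost surely, $\mathcal C_n(2c\log\log n)$ has length
\[
O\big((\log\log n/n)^{\alpha/(2\alpha+1)}\big).
\]
It contains $y_0$ for all large $n$ if $c>M_\alpha$, in particular if $c=1$. It
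misses $y_0$ infinitely often if $c<M_\alpha$.
\end{cor}

\section{Further problems}

We have characterized $M_2$ by \eqref{ratio} and shown that it governs both the
LIL and the tail of $\DD$, but we have not found it in closed form. The problem
involves two invelopes driven by the same path, and it appears harder than the
variational problem solved in \cite{DWW}.

Corollary~\ref{cor:ci} concerns a fixed $g_0$. By Theorem~\ref{thm:kink}, no fixed
critical value gives coverage uniformly over the model. The proof of that theorem
gains a constant from each dyadic scale, which suggests that the statistic is of
order $\log n$ at a kink. Can the constraint $g(x_0)=y$ be relaxed so that the
intervals become uniformly valid, while the limit $\DD$ is kept at points of
positive curvature?

\begin{thebibliography}{99}

\bibitem{BRW} Balabdaoui, F., Rufibach, K. and Wellner, J.~A. (2009). Limit
distribution theory for maximum likelihood estimation of a log-concave density.
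\emph{Ann. Statist.} \textbf{37}, 1299--1331.

\bibitem{Ban} Banerjee, M. (2007). Likelihood based inference for monotone
response models. \emph{Ann. Statist.} \textbf{35}, 931--956.

\bibitem{BW} Banerjee, M. and Wellner, J.~A. (2001). Likelihood ratio tests for
monotone functions. \emph{Ann. Statist.} \textbf{29}, 1699--1731.

\bibitem{BH} Bouleau, N. and Hirsch, F. (1991). \emph{Dirichlet Forms and
Analysis on Wiener Space}. De Gruyter, Berlin.

\bibitem{DM} Deheuvels, P. and Mason, D.~M. (1994). Functional laws of the
iterated logarithm for local empirical processes indexed by sets.
\emph{Ann. Probab.} \textbf{22}, 1619--1661.

\bibitem{DHS} Deng, H., Han, Q. and Sen, B. (2023). Inference for local
parameters in convexity constrained models. \emph{J. Amer. Statist. Assoc.}
\textbf{118}, 2721--2735.

\bibitem{DS} Deuschel, J.-D. and Stroock, D.~W. (1989). \emph{Large Deviations}.
Academic Press, Boston.

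\bibitem{Doss} Doss, C.~R. (2019). Concave regression: value-constrained
estimation and likelihood ratio-based inference. \emph{Math. Program.}
\textbf{174}, 5--39. arXiv:1805.09873.

\bibitem{DW} Doss, C.~R. and Wellner, J.~A. (2019). Inference for the mode of a
log-concave density. \emph{Ann. Statist.} \textbf{47}, 2950--2976.

\bibitem{DR} D\"umbgen, L. and Rufibach, K. (2009). Maximum likelihood estimation
of a log-concave density and its distribution function: basic properties and
uniform consistency. \emph{Bernoulli} \textbf{15}, 40--68.

\bibitem{DSS} D\"umbgen, L., Samworth, R. and Schuhmacher, D. (2011).
Approximation by log-concave distributions, with applications to regression.
\emph{Ann. Statist.} \textbf{39}, 702--730.

\bibitem{DWW} D\"umbgen, L., Wellner, J.~A. and Wolff, M. (2016). A law of the
iterated logarithm for Grenander's estimator. \emph{Stochastic Process. Appl.}
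\textbf{126}, 3854--3864. arXiv:1502.00320.

\bibitem{GJ} Groeneboom, P. and Jongbloed, G. (2015). Nonparametric confidence
intervals for monotone functions. \emph{Ann. Statist.} \textbf{43}, 2019--2054.

\bibitem{GJWa} Groeneboom, P., Jongbloed, G. and Wellner, J.~A. (2001). A
canonical process for estimation of convex functions: the ``invelope'' of
integrated Brownian motion $+t^4$. \emph{Ann. Statist.} \textbf{29}, 1620--1652.

\bibitem{GJWb} Groeneboom, P., Jongbloed, G. and Wellner, J.~A. (2001).
Estimation of a convex function: characterizations and asymptotic theory.
\emph{Ann. Statist.} \textbf{29}, 1653--1698.

\bibitem{Hil} Hildreth, C. (1954). Point estimates of ordinates of concave
functions. \emph{J. Amer. Statist. Assoc.} \textbf{49}, 598--619.

\bibitem{Mam} Mammen, E. (1991). Nonparametric regression under qualitative
smoothness assumptions. \emph{Ann. Statist.} \textbf{19}, 741--759.

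\bibitem{Mason} Mason, D.~M. (1988). A strong invariance theorem for the tail
empirical process. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{24},
491--506.

\bibitem{SW} Shorack, G.~R. and Wellner, J.~A. (1986). \emph{Empirical Processes
with Applications to Statistics}. Wiley, New York.

\bibitem{VW} van der Vaart, A.~W. and Wellner, J.~A. (1996). \emph{Weak
Convergence and Empirical Processes}. Springer, New York.

\end{thebibliography}

\end{document}
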